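\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title[The Gelfand problem in convex domains with a centre]{Singular solutions and infinite multiplicity for the Gelfand problem in convex domains with a centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Symmetry, blow-up and multiplicity results are proved for semilinear elliptic equations in convex domains whose isometries have only one common fixed point, for instance centrally symmetric ones. No plane of symmetry is required. If the nonlinearity is a power series with nonnegative coefficients, all positive bounded solutions obey estimates whose constants depend on the domain alone. They show that blow-up can occur only at the centre, and only in an asymptotically radial way. In every such domain of dimension $d\ge3$, the Gelfand problem has a solution with a single logarithmic singularity. If $3\le d\le9$, for an open and dense set of such domains, it has infinitely many bounded solutions for some value of the parameter, in both its local and its non-local form. This extends a theorem of D.D.~Joseph and T.S.~Lundgren on the ball. The proofs rely on a decomposition of the solutions into log-concave functions.
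\end{abstract}

\maketitle

\section{Introduction}

We study the positive bounded solutions of
\begin{equation}\label{Eqn:General}
\Delta u+f(u)=0
\end{equation}
which vanish on the boundary of a bounded convex domain $\Omega$ in $\R^d$. In the \emph{absolutely monotone case,} $f$ is any power series with nonnegative coefficients. In the \emph{exponential case,} we consider the \emph{local} Gelfand problem
\begin{equation}\label{Eqn:Loc}
\Delta u+\lambda\,e^u=0
\end{equation}
and the \emph{non-local} problem in which the mass $\kappa=\lambda\int_\Omega e^u\,dx$ is prescribed,
\begin{equation}\label{Eqn:NonLoc}
\Delta u+\kappa\,\frac{e^u}{\int_\Omega e^u\,dx}=0\;.
\end{equation}
We put the origin at the barycentre of $\Omega$, and call $\Omega$ \emph{centred} if no other point is fixed by all isometries of $\Omega$. Any convex domain with $\Omega=-\Omega$ is centred.

In the absolutely monotone case, we prove that solutions inherit all isometries of~$\Omega$ (Theorem~\ref{Thm:Sym}). If $\Omega$ is centred, then $f'(u(x))\le C\,|x|^{-2}$ and, near the origin, $\nabla u$ is almost radial wherever it is large. The constants depend neither on $u$ nor on $f$ (Theorem~\ref{Thm:Univ}). In the exponential case, in any centred convex domain with $d\ge3$, there are unbounded sequences of solutions, and each of them has a subsequence converging to a singular solution which behaves like $-2\log|x|$ (Theorem~\ref{Thm:Sing}). Finally, let $3\le d\le9$ and $\partial\Omega\in C^{2,\gamma}$, and join the unit ball to $\Omega$ by interpolating their gauge functions. Our main result, Theorem~\ref{Thm:Main}, is that \emph{in all but finitely many domains of this family, \eqref{Eqn:Loc} has infinitely many solutions for some $\lambda$, and \eqref{Eqn:NonLoc} has infinitely many solutions for some $\kappa$.}

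The method consists in iterating the integral form of \eqref{Eqn:General}. This writes $u$ as a superposition of functions built from products and from the Dirichlet heat flow, two operations which preserve log-concavity. To each such function we attach two numbers, which measure how far it is from being symmetric and from being isotropic. Products do not increase these numbers, and the heat flow contracts them, up to a boundary effect for the second one. For moments of high order, the contraction outweighs the instability of the solution.

\medskip Section~\ref{Sec:Abs} deals with the absolutely monotone case. Section~\ref{Sec:Exp} deals with the exponential case: we obtain singular solutions, attach a spiral of bounded solutions to each non-degenerate one, and prove that non-degenerate ones exist.

\medskip Let us place these results in the literature. For supercritical nonlinearities in star-shaped domains, the solution is unique for small $\lambda$, by the work of K.~Schmitt \cite{Schm} and R.~Schaaf \cite{Scha}. J.~Dolbeault and R.~Sta\'nczy \cite{DS}, whose paper is our starting point, simplified the proof and treated non-local problems, with uniqueness for small masses and non-existence for large ones. Our concern is the range in between. In a ball, solutions are radial \cite{GNN} and form a curve which, for $3\le d\le9$, oscillates infinitely often around a singular solution. This is due to I.M.~Gelfand \cite{Ge} for $d=3$ and to D.D.~Joseph and T.S.~Lundgren \cite{JL} in general.

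In other domains, E.N.~Dancer and A.~Farina \cite{Da08,DF} proved that the branch has infinitely many bifurcation points, which may be turning points. This does not show that the number of solutions is unbounded, and we know of no earlier example of a convex domain, other than a ball, with infinitely many bounded solutions for one value of $\lambda$. Non-radial singular solutions were built by perturbation of the radial one by Y.~R\'eba\"{\i} \cite{Re} and, in domains close to a ball, by J.~D\'avila and L.~Dupaigne \cite{DD}. Far from the ball, the difficulty is to control the singularities, which could be non-radial or, if $d\ge4$, non-isolated. Even for the extremal solution, the structure of the singular set is among the problems raised by H.~Brezis in \cite{Br}; see \cite{FF} for recent bounds on its dimension. In planar convex domains, uniqueness for $f(u)=u^p$, and hence symmetry, has just been obtained in \cite{BCDT,CLPZZ}.

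Several of our tools are borrowed. The iteration is an analytic form of the branching Brownian motion of H.P.~McKean \cite{McK}. Superpositions of symmetric log-concave functions go back to T.W.~Anderson and S.~Sherman \cite{An,Sh}. We use the concavity theorems of \cite{AC,BL,Ke,KL} and a matrix maximum principle in the spirit of \cite{Ha}. The matching in Section~\ref{Sec:Spiral} is modelled on the radial analysis of \cite{BN}, in weighted spaces similar to those of \cite{MP}. Analytic continuation of branches is an idea of Dancer \cite{Da73}; see also \cite{BT}.

\section{The absolutely monotone case}\label{Sec:Abs}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded convex domain of diameter $D$, and $G\subset O(d)$ its group of isometries. No smoothness is assumed. We suppose that
\begin{equation}\label{Hyp}
f(u)=\sum_{k\ge0}f_k\,u^k\,,\quad f_k\ge0\;.
\end{equation}
A \emph{solution} is a positive solution in $L^\infty\cap H^1_0(\Omega)$ whose supremum is less than the radius of convergence of $f$. We denote by $P_\tau=e^{\tau\Delta}$ the Dirichlet heat semigroup and by $p_\tau(x,y)$ its kernel, so that $(-\Delta)^{-1}=\int_0^\infty P_\tau\,d\tau$. The quantity $\|P_\tau1\|_\infty$ is at most~$1$ and decays exponentially.

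\subsection{Log-concavity and the heat flow}

A positive function $\varphi$ on $\Omega$ is \emph{$c$-log-concave,} with $c\ge0$, if $-\log\varphi-c\,|x|^2/2$ is convex.

\begin{lemma}\label{Lem:Heat}
If $\varphi$ is $c$-log-concave and $b$ is $L$-Lipschitz, then $P_\tau\varphi$ is $\frac c{1+2\tau c}$-log-concave and $\log\big(P_\tau(e^b\varphi)/P_\tau\varphi\big)$ is $\frac L{1+2\tau c}$-Lipschitz. Moreover, $p_\tau(\cdot,0)$ is $\frac1{2\tau}$-log-concave and $\log\big(p_\tau(\cdot,y)/p_\tau(\cdot,0)\big)$ is $\frac D{2\tau}$-Lipschitz for any $y\in\Omega$.
\end{lemma}

\begin{proof}
Let $H_h$ be the heat semigroup of $\R^d$, acting on functions extended by zero. For a given $x$, let $\mu_b$ be the probability measure on $\Omega$ proportional to $e^{b(y)-|x-y|^2/4h}\varphi(y)\,dy$. The density of $\mu_0$ is $k$-log-concave with $k=c+1/(2h)$. Hence its covariance is at most $1/k$, see \cite{BL}, and
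\[
-D^2\log H_h\varphi(x)=\frac1{2h}-\frac{{\rm Cov}\,\mu_0}{4h^2}\ge\frac c{1+2hc}\;.
\]
The measure $\mu_0$ also satisfies the Talagrand and logarithmic Sobolev inequalities with constant $k$, see \cite{OV}. They bound the Wasserstein distance by
\[
W_2(\mu_b,\mu_0)^2\le\frac2k\int\log\frac{d\mu_b}{d\mu_0}\,d\mu_b\le\frac1{k^2}\int|\nabla b|^2\,d\mu_b\le\frac{L^2}{k^2}\;.
\]
The gradient of $\log\big(H_h(e^b\varphi)/H_h\varphi\big)$ at $x$ is the difference of the barycentres of $\mu_b$ and $\mu_0$ divided by $2h$. Its length is therefore at most $L/(1+2hc)$. We iterate these two bounds and use the pointwise convergence of $(\mathbf 1_\Omega\,H_{\tau/n})^n$ to $P_\tau$ as $n=2^j\to\infty$. For the kernel, take $\varphi=e^{-c|x|^2/2}$, $b=c\,x\cdot y$, normalize, and let $c\to\infty$.
\end{proof}

The boundary condition produces a strict gain. Say that a smooth positive function $\varphi$ has \emph{modulus} $m$ if, for all $x\ne y$ in $\Omega$,
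\[
\big(\nabla\log\varphi(x)-\nabla\log\varphi(y)\big)\cdot\frac{y-x}{|y-x|}\ge2\,m\Big(\frac{|y-x|}2\Big)\,.
\]
Multiplication by a smooth log-concave function preserves this property. Let $h_c(z,t)$ be the bounded solution of the heat equation on $\R$ with initial datum $e^{-cz^2/2}\,\mathbf 1_{[-D,D]}$, and let $m_c:=-\partial_z\log h_c$ for $0\le z\le D/2$. By \cite[Theorem~4.1]{AC},
\begin{equation}\label{AC}
\mbox{\em if $\varphi$ has modulus $m_c(\cdot,t)$, $t\ge0$, then $P_\tau\varphi$ has modulus $m_c(\cdot,t+\tau)$.}
\end{equation}
That theorem is stated in smooth uniformly convex domains, for data vanishing on the boundary with a non-zero gradient. To get \eqref{AC}, exhaust $\Omega$ by such domains, multiply $\varphi$ by $1-e^{-n\rho}$, where $\rho$ is a smooth concave defining function, and pass to the limit.

\begin{lemma}\label{Lem:Gain}
{\rm(i)} There is a non-decreasing function $g:(0,\infty)\to(0,1]$ such that $P_\tau\varphi$ is $\big(\frac c{1+2\tau c}+g(\tau)\big)$-log-concave whenever $\varphi$ is $c$-log-concave.

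{\rm(ii)} There is a constant $c_0>0$ with the following property. If a smooth log-concave function is alternately evolved by the heat flow and multiplied by smooth log-concave functions, and the total time is at least $1$, then the result is $c_0$-log-concave.
\end{lemma}

\begin{proof}
We have $\partial_zm_c=1/(2t)-{\rm Var}/(4t^2)$, where Var is the variance of a Gaussian of variance $(c+1/(2t))^{-1}$ conditioned to lie in $[-D,D]$. Conditioning strictly reduces this variance, so $\partial_zm_c>c/(1+2tc)$. For a given $t>0$, the difference is at least some $g_0(t)\in(0,1]$ on the compact set $0\le z\le D/2$, $0\le c\le1/(2t)$.

If $t\le\tau/2$, Lemma~\ref{Lem:Heat} shows that $P_{\tau-t}\varphi$ is $c'$-log-concave with $c'=c/(1+2(\tau-t)c)\le1/(2t)$. Applying \eqref{AC} during the remaining time $t$, we get (i) with $g(\tau)=\sup_{t\le\tau/2}g_0(t)$. For (ii), apply \eqref{AC} with $c=0$ during the last unit of time. The result has modulus $m_0(\cdot,1)$.
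\end{proof}

We shall also use the torsion function $w:=(-\Delta)^{-1}1$. By \cite{Ke}, $v=-\sqrt w$ is convex. It solves $\Delta v=(1+2|\nabla v|^2)/(-2v)$, where the right hand side is positive and its reciprocal is convex in $v$. By \cite{KL}, $D^2v$ then has constant rank. This rank is $d$, because the range of $\nabla v$ contains a neighbourhood of $0$. Hence
\begin{equation}\label{Torsion}
-D^2\log w>0\quad\mbox{in }\Omega\;.
\end{equation}

\subsection{Symmetry}

Let $\A$ be the smallest set of functions which contains $w$ and $p_\tau(\cdot,0)$ for $0<\tau\le1$, and is stable under products, under multiplication by positive constants and under all $P_\tau$. Its elements are smooth, positive, log-concave and $G$-invariant. A \emph{mixture} is an integral $\int\varphi\,d\nu$ of a measurable family of elements of $\A$ with respect to a positive $\sigma$-finite measure. For any integral $v=\int\varphi\,d\nu$ of nonnegative functions, Tonelli's theorem gives
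\begin{equation}\label{Tree}
(-\Delta)^{-1}f(v)=f_0\,w+\sum_{k\ge1}f_k\int_0^\infty\!\!\int P_\tau(\varphi_1\cdots\varphi_k)\,d\nu^{\otimes k}\,d\tau\;.
\end{equation}
In particular, this operation maps mixtures to mixtures.

\begin{proposition}\label{Prop:Mixture}
If \eqref{Hyp} holds, any solution of \eqref{Eqn:General} is a uniform limit of mixtures.
\end{proposition}

\begin{proof}
We build representations $u=\int e^b\varphi\,d\nu_n$ in which each term comes with two numbers $c$ and $\ell$, such that $\varphi\in\A$ is $c$-log-concave and $b$ is $\ell c$-Lipschitz. For $n=0$ we write
\[
u=\int_0^\infty\!\!\int_\Omega p_\tau(\cdot,y)\,f(u(y))\,dy\,d\tau
\]
and take $\varphi=p_\tau(\cdot,0)$, $c=1/(2\tau)$ and $\ell=D$. To go from $n$ to $n+1$, we apply \eqref{Tree} to $u=(-\Delta)^{-1}f(u)$. To the term $w$ we give $b=0$ and $c=\ell=0$. To the term $P_\tau(\prod_je^{b_j}\varphi_j)$ we give $\varphi=P_\tau(\prod_j\varphi_j)$ and, with $s=\sum_jc_j$,
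\[
c=\frac s{1+2\tau s}+g(\tau)\;,\quad\ell=\frac{\max_j\ell_j}{1+2\tau g(\tau)}\;.
\]
This is allowed by Lemmas~\ref{Lem:Heat} and~\ref{Lem:Gain}, since $s/(1+2\tau s)\le1/(2\tau)$.

Let $E_n:=\int\ell^q\,e^b\varphi\,d\nu_n$, so that $E_0=D^q\,u$. From $\max_j\ell_j^q\le\sum_j\ell_j^q$ we get
\[
E_{n+1}\le\int_0^\infty\big(1+2\tau g(\tau)\big)^{-q}\,P_\tau\big[f'(u)\,E_n\big]\,d\tau\;.
\]
By dominated convergence, we can choose $q$, depending on $\|f'(u)\|_\infty$, such that $\|E_{n+1}\|_\infty\le\|E_n\|_\infty/2$ for all $n$.

Take $\eta\in(0,1)$ and discard the terms for which $\ell>\eta^2$ or the last time $\tau$ is less than $\eta$. They contribute at most $\eta^{-2q}\|E_n\|_\infty+\eta\,\|f(u)\|_\infty$ to $u$. In the other terms, $c\le1+1/(2\eta)$, so that $|b-b(0)|\le2\eta D$. Replacing $b$ by $b(0)$ in these terms gives a mixture. It is as close to $u$ as we wish if we take first $\eta$ small and then $n$ large.
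\end{proof}

Mixtures are $G$-invariant, and so is $u$. If $\Omega$ is centred, the gradient of a $G$-invariant function vanishes at the origin. By Lemma~\ref{Lem:Gain}, any $G$-invariant log-concave function $\varphi$ then satisfies $x\cdot\nabla P_\tau\varphi\le-g(\tau)\,|x|^2P_\tau\varphi$. This linear inequality passes to $f(u)$, which is a uniform limit of integrals of such functions. After an integration in $\tau$, we have proved the following result.

\begin{theorem}\label{Thm:Sym}
Assume that $\Omega$ is a bounded convex domain and that \eqref{Hyp} holds. Any solution $u$ of \eqref{Eqn:General} is invariant under all isometries of $\Omega$. If $\Omega$ is centred, then $x\cdot\nabla u<0$ in $\Omega\setminus\{0\}$.
\end{theorem}

\subsection{Universal estimates}

From now on $\Omega$ is centred. Fix a ball $B_R\Subset\Omega$ centred at the origin, let $\beta(x):=(1-|x|^2/R^2)^2$, and choose $\Lambda\ge4/R^2$ such that
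\[
\Delta\beta\ge-2\Lambda\,\beta\quad\mbox{and}\quad\Delta(1/\beta)\le2\Lambda/\beta^2\quad\mbox{in }B_R\;.
\]
For $\varphi\in\A$, let $c^-(\varphi)$ be the largest number, and $c^+(\varphi)$ the smallest number in $[\Lambda,\infty)$, such that
\[
c^-\beta\le-D^2\log\varphi\le c^+/\beta\quad\mbox{in }B_R\;.
\]
Under products, $c^-$ is superadditive and $c^+$ is subadditive. The \emph{anisotropy} of $\varphi$ is $a(\varphi):=c^+/c^--1\ge0$. Constants in this section depend only on $d$, $D$, $R$ and on positive upper and lower bounds for $-D^2\log w$ in $B_R$.

\begin{lemma}\label{Lem:Aniso}
There are constants $Q$ and $C$ such that $c^+\le Q\,c^-$ on $\A$ and, if $\varphi=P_\tau(\varphi_1\cdots\varphi_k)$ with $\varphi_j\in\A$ and $S=\sum_jc^+(\varphi_j)$, then $c^+(\varphi)\le\min\{S,\Lambda+\frac1{2\tau}\}$ and
\begin{equation}\label{Contraction}
a(\varphi)\le\frac1{1+2\tau S}\sum_j\frac{c^+(\varphi_j)}S\,a(\varphi_j)+C\min\{\tau,1\}\;.
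\end{equation}
\end{lemma}

\begin{proof}
\emph{Barriers.} Let $\Phi\in\A$, and let $Y$ and $Z$ solve
\[
Y'=-2Y(Y-\Lambda)\;,\quad Z'=-2Z(Z+\Lambda)\;,
\]
with $Y(0)\ge c^+(\Phi)$ and $0\le Z(0)\le c^-(\Phi)$. We claim that
\begin{equation}\label{Barriers}
Z(t)\le c^-(P_t\Phi)\le c^+(P_t\Phi)\le Y(t)\;.
\end{equation}
With $\psi=-\log P_t\Phi$ and $\mathcal H=\partial_t-\Delta+2\nabla\psi\cdot\nabla$, the matrix $M=D^2\psi\ge0$ solves $\mathcal HM=-2M^2$. Since $x\cdot\nabla\psi\ge0$, we have $\nabla\psi\cdot\nabla\beta\le0$. Together with $\beta\le1$ and $Y\ge\Lambda$, this gives
\[
\mathcal H(Z\beta)\le-2\,(Z\beta)^2\,,\quad\mathcal H(Y/\beta)\ge-2\,(Y/\beta)^2\,.
\]
Suppose that $Z\beta-Me\cdot e$ has a positive maximum over $x\in\overline B_R$, $|e|=1$ and $0\le t\le t_1$. It is achieved with $x\in B_R$, $t>0$ and $Me=m\,e$, where $0\le m<Z\beta$. At that point $0\le\mathcal H(Z\beta-Me\cdot e)\le2\,(m^2-Z^2\beta^2)<0$, a contradiction. The same argument applies to $Me\cdot e-Y/\beta$, which proves \eqref{Barriers}. Notice that $Y$ is non-increasing and
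\[
\frac{Y(0)}{1+2t\,Y(0)}\le Y(t)\le\Lambda+\frac1{2t}\;.
\]
This gives the bound on $c^+(\varphi)$.

\emph{A lower bound for $c^-$.} By \eqref{Torsion} and Lemma~\ref{Lem:Heat}, $c^-$ has a positive lower bound on the generators of $\A$. Any element of $\A$ is obtained from a generator by heat flows and multiplications by log-concave functions. We use \eqref{Barriers} if the total time is less than~$1$, and Lemma~\ref{Lem:Gain}~(ii) otherwise. This gives $c^-\ge c_1>0$ on $\A$.

\emph{The ratio.} For $p_\tau(\cdot,0)$ we have $c^-\ge1/(2\tau)$ and $c^+\le\Lambda+1/(2\tau)$. So we can choose $Q\ge1+2\Lambda/c_1$ such that $c^+\le Q\,c^-$ on the generators. Products preserve this inequality. Along the flow, $(\log(Y/Z))'=4\Lambda-2\,(Y-Z)$ is nonpositive if $Z\ge c_1$ and $Y\ge QZ$, while $Y/c_1$ is always non-increasing. Hence $Y\le Q\max\{Z,c_1\}$ is preserved, and $c^+\le Q\,c^-$ on $\A$.

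\emph{The contraction.} Take $\Phi=\prod_j\varphi_j$, $Y(0)=S$ and $Z(0)=\sum_jc^-(\varphi_j)$. Then $A=Y/Z-1$ solves $A'=4\Lambda\,(1+A)-2YA$, with $A(0)\le Q$. Therefore $A(\tau)\le A(0)/(1+2\tau S)+C\tau$ for $\tau\le1$. Now $1+A(0)$ is the harmonic mean of the numbers $1+a(\varphi_j)$ with weights $c^+(\varphi_j)/S$, so it is at most their arithmetic mean. This proves \eqref{Contraction} for $\tau\le1$. For $\tau>1$ we use $a\le Q$.
\end{proof}

We write $r=|x|$, and $\nabla_Tu$ for the component of $\nabla u$ orthogonal to $x$.

\begin{theorem}\label{Thm:Univ}
Assume that $\Omega$ is a centred bounded convex domain. There are constants $C>0$ and $\theta\in(0,1)$, depending only on $\Omega$, such that for any $f$ as in \eqref{Hyp} and any solution $u$ of \eqref{Eqn:General},
\begin{align}
f'(u)&\le C\,|x|^{-2}&&\mbox{in }\Omega\setminus\{0\}\;,\label{Univ1}\\
|\nabla_Tu|&\le C\,\|u\|_{L^1(\Omega)}^\theta\,|\partial_ru|^{1-\theta}&&\mbox{in }B_{R/2}\setminus\{0\}\;.\label{Univ2}
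\end{align}
\end{theorem}

\begin{proof}
In all mixtures we normalize the functions by $\varphi(0)=1$, so that $\varphi\le1$. Since $\beta\ge1/2$ in $B_{R/2}$,
\begin{equation}\label{Gauss}
e^{-c^+r^2}\le\varphi(x)\le e^{-c^+r^2/(4Q)}\quad\mbox{if }r\le R/2\;.
\end{equation}
By Proposition~\ref{Prop:Mixture}, $v:=u-u(x)$ is then nonnegative in the ball $B_\rho$, $\rho=r/(2\sqrt Q)$. In this ball, $-\Delta v>f'(u(x))\,v$ by convexity of $f$. Testing with the first Dirichlet eigenfunction of $B_\rho$ gives \eqref{Univ1} for $r\le R/2$. For the other points, we use the monotonicity of $u$ along rays.

Let $n\ge1$, let $u_0$ be a mixture close to $u$, and define $u_{j+1}:=(-\Delta)^{-1}f(u_j)$. If $u_0$ is close enough to $u$, depending on $n$, then for all $j\le n$
\[
f'(u_j)\le C\,|x|^{-2},\quad\|u_j\|_1\le2\,\|u\|_1\;,\quad\|f(u_j)\|_\infty\le2\,\|f(u)\|_\infty\;.
\]
By \eqref{Tree}, $u_j=\int\varphi\,d\nu_j$ is a mixture. Apart from the term $f_0\,w$, the measure $\nu_{j+1}$ is $\sum_kf_k\,P_\tau(\varphi_1\cdots\varphi_k)(0)\,d\nu_j^{\otimes k}\,d\tau$. Its marginal in $\tau$ is at most $P_\tau[f(u_j)](0)\,d\tau$. For an exponent $q\ge d+1$ to be chosen, let
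\[
I_j:=\int a^q\sqrt{c^+}\,d\nu_j\;.
\]
Since $a\le Q$ and $c^+\le\Lambda+1/(2\tau)$, $I_1$ has a bound which depends on $f$ and $u$, but not on $n$ or $u_0$. By Minkowski's inequality, $I_{j+1}^{1/q}\le(I')^{1/q}+(I'')^{1/q}$. Here $I'$ comes from the first term in \eqref{Contraction}, and $I''$ from the second one and from $f_0\,w$.

To estimate $I'$, we use $c^+(\varphi)\le S$, $P_\tau(\varphi_1\cdots\varphi_k)(0)\le1$ and Jensen's inequality, and integrate $(1+2\tau S)^{-q}$ in $\tau$. This gives
\begin{align*}
I'&\le\frac1{2(q-1)}\sum_{k\ge1}k\,f_k\int a(\varphi_1)^q\,c^+(\varphi_1)\,S^{-3/2}\,d\nu_j^{\otimes k}\\
&=\frac3{4(q-1)}\int a^q\,c^+\int_0^\infty\frac{N(s)\,ds}{(c^++s)^{5/2}}\;d\nu_j\;,
\end{align*}
where
\[
N(s):=\sum_{k\ge1}k\,f_k\;\nu_j^{\otimes(k-1)}\big\{c^+(\varphi_2)+\dots+c^+(\varphi_k)\le s\big\}\;.
\]
If $s\ge\Lambda$ and $|x|=s^{-1/2}$, then \eqref{Gauss} shows that $N(s)\le e\,f'(u_j(x))\le Cs$. Hence $N(s)\le N(c^++s)\le C\,(c^++s)$ for all $s\ge0$, and $I'\le C\,I_j/(q-1)$ with $C$ independent of $q$. We now fix $q$, depending only on $\Omega$, such that $I'\le I_j/2$.

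To estimate $I''$, we use $f_0\,w\le u$ and
\[
\int_t^\infty P_\tau[f(u_j)](0)\,d\tau=P_tu_{j+1}(0)\le C\,t^{-d/2}\,\|u\|_1\;.
\]
We obtain
\begin{align*}
I''&\le Cf_0+C\int_0^\infty\min\{\tau,1\}^{q-1/2}\,P_\tau[f(u_j)](0)\,d\tau\\
&\le Cf_0+C\,\|u\|_1\int_0^1t^{q-(d+3)/2}\,dt\le C\,\|u\|_1\;.
\end{align*}
Thus $I_{j+1}^{1/q}\le2^{-1/q}I_j^{1/q}+C\,\|u\|_1^{1/q}$, and we can fix $n$ so large that $I_n\le C\,\|u\|_1$.

For $\varphi\in\A$ and $r\le R/2$, we have $-\nabla\log\varphi(x)=\overline Mx$ for a symmetric matrix with $c^-\beta(x)\le\overline M\le c^+/\beta(x)$. Therefore
\[
|\nabla_T\varphi|\le C\,(a+r^2)\,|\partial_r\varphi|\;,\quad0\le-\partial_r\varphi\le2\,c^+r\,e^{-c^+r^2/(4Q)}\,.
\]
In particular $|\partial_r\varphi|\le C\sqrt{c^+}$ and $r^{2q}|\partial_r\varphi|\le C\,(c^+)^{-d/2}\le C\,\|\varphi\|_1$. All radial derivatives have the same sign, so H\"older's inequality for the measure $|\partial_r\varphi|\,d\nu_n$ gives
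\[
|\nabla_Tu_n|\le C\,\big(I_n+\|u_n\|_1\big)^{1/q}\,|\partial_ru_n|^{1-1/q}\,.
\]
As $u_0\to u$, $u_n$ converges to $u$ in $C^1_{\rm loc}(\Omega)$. This proves \eqref{Univ2} with $\theta=1/q$.
\end{proof}

\noindent{\bf Examples}
\begin{enumerate}
\item\emph{Exponential case:} $f(u)=\lambda\,e^u$. This is the subject of Section~\ref{Sec:Exp}.
\item\emph{Power law case:} $f(u)=\lambda\,(1+u)^p$, where $p\ge2$ is an integer. Then $\lambda\,(1+u)^{p-1}\le C\,|x|^{-2}$, however supercritical $p$ may be.
\item\emph{Singular case:} $f(u)=\lambda\,(1-u)^{-p}$, with any real $p>0$. If $\lambda$ stays away from~$0$, solutions can approach the value $1$ only at the origin.
\end{enumerate}
Since the constants do not depend on $f$, it makes no difference whether $\lambda$ is given or is determined by a non-local condition.

\section{The exponential case}\label{Sec:Exp}

In this section $d\ge3$ and $\Omega$ is a centred bounded convex domain. The function
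\[
V_0(x):=\log\frac{2\,(d-2)}{|x|^2}
\]
solves $\Delta V_0+e^{V_0}=0$.

\subsection{Singular solutions}

Let $(\lambda,u)$ be a solution of \eqref{Eqn:Loc}. Testing with the first eigenfunction gives $\lambda\le C$. By \eqref{Univ1}, $0\le-\Delta u\le C\,|x|^{-2}$. Comparing $u$ with the Newtonian potential of $-\Delta u$, we find that $u$ is bounded in $L^1(\Omega)$ and on compact subsets of $\overline\Omega\setminus\{0\}$, and that $|\nabla u|\le C/|x|$ in $B_{R/2}$. Let $\bar u(r)$ be the mean of $u$ on $\partial B_r$. From \eqref{Univ2} we deduce that
\begin{equation}\label{Osc}
|u(x)-\bar u(|x|)|\le C\,|x|^\theta\quad\mbox{in }B_{R/2}\;.
\end{equation}
For $t\le t_0:=\log(R/2)$, the function $z(t):=\bar u(e^t)+\log\lambda-V_0(e^t)$ therefore satisfies $z\le C$, $|z'|\le C$ and
\begin{equation}\label{ODE}
z''+(d-2)\,z'+2\,(d-2)\,(e^z-1)=O(e^{\theta t})\;.
\end{equation}
Its energy $H:=\frac12\,(z')^2+2\,(d-2)\,(e^z-1-z)$ satisfies $H'=-(d-2)\,(z')^2+O(e^{\theta t})$.

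Let $\varepsilon:=(\lambda\,e^{u(0)})^{-1/2}$ and assume that $\varepsilon\le R/2$. Since $-\Delta u\le\varepsilon^{-2}$, we have $u(0)-\bar u(\varepsilon)\le1/(2d)$, and so $z(\log\varepsilon)\ge-C$. Hence $H$ and $|z|$ are bounded on $[\log\varepsilon,t_0]$ by a constant depending only on $\Omega$. At $t=t_0$, this gives $\log\lambda\ge-C$.

Consider now a sequence of solutions with $u_n(0)\to\infty$. Then $\varepsilon_n\to0$, because $u_n\le\varepsilon_n^{-2}\,w$. Along a subsequence, $\lambda_n\to\lambda>0$ and $u_n\to u$ uniformly on compact subsets of $\overline\Omega\setminus\{0\}$. The convergence also holds in $H^1_0(\Omega)$, since $|x|^{-2}\in L^{2d/(d+2)}(\Omega)$. The limit satisfies \eqref{Osc} and \eqref{ODE}, with $|z|+|z'|\le C$ on the whole of $(-\infty,t_0]$.

If the right hand side of \eqref{ODE} is replaced by $0$, any solution which is bounded on~$\R$ tends to the equilibrium as $t\to-\infty$. It vanishes identically, since $H$ is nonnegative and non-increasing. By compactness of translates, $(z,z')$ therefore tends to $0$ as $t\to-\infty$, uniformly with respect to all possible limits $u$. The equilibrium is exponentially stable for increasing $t$, so integrating \eqref{ODE} from $-\infty$ gives $|z|\le C\,e^{\theta t}$.

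Finally, for any $M>0$ there is a solution with $u(0)=M$. To see this, apply Schauder's theorem to the map $u\mapsto M\,(-\Delta)^{-1}e^u/\|(-\Delta)^{-1}e^u\|_\infty$ on the set of continuous functions with $0\le u\le M$. We have shown the following.

\begin{theorem}\label{Thm:Sing}
Assume that $\Omega$ is a centred bounded convex domain in $\R^d$, $d\ge3$. There are solutions $(\lambda_n,u_n)$ of \eqref{Eqn:Loc} with $\|u_n\|_\infty\to\infty$. Any such sequence has a subsequence which converges, in $\R\times H^1_0(\Omega)$ and uniformly away from the origin, to a weak solution $(\lambda,u)$ of \eqref{Eqn:Loc} such that
\begin{equation}\label{SingBound}
|\log\lambda|\le C\;,\quad\Big|\,u(x)-\log\frac{2\,(d-2)}{\lambda\,|x|^2}\,\Big|\le C\,|x|^\theta\quad\mbox{in }\Omega\setminus\{0\}\;.
\end{equation}
The constants $C$ and $\theta$ depend only on $\Omega$.
\end{theorem}

In particular, if the extremal solution, which is the increasing limit of the minimal solutions, is unbounded, then the origin is its only singular point.

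\subsection{The linearized problem}

From now on $3\le d\le9$, and $G$ may be any closed group of isometries of $\Omega$ which fixes only the origin. The expansion of a $G$-invariant function in spherical harmonics has no term of degree one. Let
\[
\sigma:=\frac{d-2}2\;,\quad\omega:=\frac12\sqrt{(d-2)(10-d)}\;.
\]
Let $V$ be the radial solution of $\Delta V+e^V=0$ in $\R^d$ with $V(0)=0$, and $V_\varepsilon(x):=V(x/\varepsilon)-2\log\varepsilon$. In the phase plane analysis of \cite{JL}, $V$ corresponds to an orbit which converges to a focus with eigenvalues $-\sigma\pm i\omega$. Thus, for some complex number $A\ne0$,
\begin{equation}\label{Focus}
V(r)-V_0(r)={\rm Re}\big(A\,r^{-\sigma+i\omega}\big)+O(r^{-2\sigma})\quad\mbox{as }r\to\infty\;,
\end{equation}
and this expansion can be differentiated. Since $V$ is decreasing, $-V'\ge r\,e^V/d$, and so $e^{-V}\ge1+r^2/(2d)$. As $r^2e^V\to2\,(d-2)$, the number $\eta:=2d-\sup r^2e^V$ is positive. Let $b_-<-2\sigma$ and $b_+>0$ be the roots of $b^2+2\sigma b=\eta$, and fix $\delta$ with $0<\delta<\min\{\theta,b_+,1/2\}$.

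By a \emph{singular solution} we mean a $G$-invariant solution $(\lambda,u)$ of \eqref{Eqn:Loc} in $\Omega\setminus\{0\}$ which vanishes continuously on $\partial\Omega$ and satisfies
\[
v:=u+\log\lambda-V_0=O(|x|^\delta)\;.
\]
For $\varepsilon\ge0$, let $L_\varepsilon:=\Delta+e^{V_\varepsilon+v}$. Equations involving $L_\varepsilon$ are understood in $\Omega\setminus\{0\}$, for $G$-invariant functions which are continuous on $\overline\Omega\setminus\{0\}$. The singular solution is \emph{non-degenerate} if $\xi=0$ is the only solution of $L_0\,\xi=0$ which is $O(|x|^\delta)$ and constant on $\partial\Omega$.

An \emph{$\varepsilon$-weight} is a positive function $\varrho$ such that
\begin{equation}\label{Weight}
\Big(\frac{r'}r\Big)^\delta\le\frac{\varrho(r')}{\varrho(r)}\le\Big(\frac{r'}r\Big)^\delta\Big(\frac{r+\varepsilon}{r'+\varepsilon}\Big)^\sigma\quad\mbox{for }0<r'\le r\;.
\end{equation}
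We set $\|\xi\|_\varrho:=\sup_\Omega|\xi(x)|/\varrho(|x|)$.

\begin{lemma}\label{Lem:Apriori}
Let $v=O(|x|^\delta)$ be any continuous $G$-invariant function. There are positive constants $r_0$ and $C$ such that, for any $\varepsilon\ge0$, any $\varepsilon$-weight $\varrho$ and any $G$-invariant $\xi$ with $\|\xi\|_\varrho<\infty$,
\[
\|\xi\|_\varrho\le C\,\big\||x|^2L_\varepsilon\xi\big\|_\varrho+C\sup_{|x|\ge r_0}|\xi|/\varrho\;.
\]
\end{lemma}

\begin{proof}
We work in $B_{2r_0}$, with $t=\log r$. Let $K=r^2e^{V_\varepsilon}$ and $F=r^2\Delta\xi+K\xi$. Then $|F|\le B\varrho$, where $B=\||x|^2L_\varepsilon\xi\|_\varrho+C\,r_0^\delta\,\|\xi\|_\varrho$.

The spherical mean solves $\bar\xi''+2\sigma\bar\xi'+K\bar\xi=\bar F$. By \eqref{Focus}, $K-2\,(d-2)$ is integrable on $t>\log\varepsilon$, and $K$ is integrable on $t<\log\varepsilon$, uniformly in $\varepsilon$. By Gronwall's lemma, the propagator from $t'$ to $t\ge t'$ is bounded by $C\,(e^{t'}+\varepsilon)^\sigma(e^t+\varepsilon)^{-\sigma}$. By the equation, $\bar\xi'$ is $O(\varrho)$, like $\bar\xi$. In view of \eqref{Weight}, the initial term in the variation of constants formula vanishes as $t'\to-\infty$, and
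\[
|\bar\xi(t)|\le C\,B\,\varrho(e^t)\int_{-\infty}^te^{\delta(t'-t)}\,dt'\le C\,B\,\varrho(e^t)\;.
\]

The function $\xi-\bar\xi$ contains only harmonics of degree at least two, whose eigenvalues are at least $2d$. Its norm $N(t)$ in $L^2(\mathbb S^{d-1})$ thus satisfies, in the weak sense,
\begin{equation}\label{NonRadial}
N''+2\sigma N'\ge\eta\,N-C\,B\,\varrho\;.
\end{equation}
Moreover $N=o(e^{b_-t})$ as $t\to-\infty$. With $t_1=\log(2r_0)$, the maximum principle gives
\[
N(t)\le N(t_1)\,e^{b_+(t-t_1)}+C\,B\int_{-\infty}^{t_1}\min\big\{e^{b_-(t-t')},e^{b_+(t-t')}\big\}\,\varrho(e^{t'})\,dt'\,.
\]
By \eqref{Weight}, this is at most $C\,\big(B+N(t_1)/\varrho(2r_0)\big)\,\varrho(e^t)$.

Interior estimates on dyadic annuli turn these two bounds into a pointwise bound in $B_{r_0}$. The constants do not depend on $r_0$, so the term $C\,r_0^\delta\,\|\xi\|_\varrho$ is absorbed if $r_0$ is small.
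\end{proof}

\begin{lemma}\label{Lem:Inverse}
Consider a non-degenerate singular solution.

{\rm(i)} If $L_0\,\xi=0$, $\xi=O(|x|^{\delta-\sigma})$ and $\xi$ is constant on $\partial\Omega$, then $\xi=0$.

{\rm(ii)} Let $\varepsilon>0$ be small, $\varrho$ an $\varepsilon$-weight, and $F$ a $G$-invariant function with $\||x|^2F\|_\varrho<\infty$. Then $L_\varepsilon\xi=F$ has a unique solution which is constant on $\partial\Omega$ and has $\|\xi\|_\varrho<\infty$. It satisfies $\|\xi\|_\varrho\le C\,\||x|^2F\|_\varrho$, with $C$ independent of $\varepsilon$ and $\varrho$. The same holds for $\varepsilon=0$ and $\varrho=r^\delta$.
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{Lem:Apriori} with the $0$-weights $r^\delta+r^{\delta-\sigma}/n$ and let $n\to\infty$. This gives $\xi=O(|x|^\delta)$, hence $\xi=0$.

Suppose that the estimate in (ii) fails. Then we can find $\varepsilon_n\to0$, weights with $\varrho_n(r_0)=1$, and functions $\xi_n$, constant on $\partial\Omega$, such that $\|\xi_n\|_{\varrho_n}=1$ and $\||x|^2L_{\varepsilon_n}\xi_n\|_{\varrho_n}\to0$. A subsequence converges uniformly on compact subsets of $\overline\Omega\setminus\{0\}$. The limit is not zero by Lemma~\ref{Lem:Apriori}, and it is $O(|x|^{\delta-\sigma})$ by \eqref{Weight}. This contradicts~(i).

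For a fixed $\varepsilon>0$, $\varrho$ is comparable to $r^\delta$ and the potential of $L_\varepsilon$ is bounded. Let $TF:=(-\Delta)^{-1}F-[(-\Delta)^{-1}F](0)$. The problem reads $\xi-T(e^{V_\varepsilon+v}\xi)=-TF$ in the space of $G$-invariant continuous functions which are $O(|x|^\delta)$. The function $TF$ belongs to this space, and $T$ maps bounded sets of $L^\infty$ to relatively compact sets for its norm. Existence follows from the Fredholm alternative. Finally, $r^\delta$ is an $\varepsilon$-weight for every $\varepsilon$, so we may let $\varepsilon\to0$.
\end{proof}

\subsection{A spiral of bounded solutions}\label{Sec:Spiral}

\begin{proposition}\label{Prop:Spiral}
Let $(\lambda,u)$ be a non-degenerate singular solution, with mass $\kappa$. For small $\varepsilon>0$ there is a continuous family of bounded solutions $(\lambda_\varepsilon,u_\varepsilon)$ of \eqref{Eqn:Loc}, with masses $\kappa_\varepsilon$, such that $\lambda_\varepsilon\,e^{u_\varepsilon(0)}=\varepsilon^{-2}$. As $\varepsilon\to0$, $u_\varepsilon\to u$ away from the origin and, for some invertible real matrix $\mathsf M$,
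\begin{equation}\label{Spiral}
\begin{pmatrix}\log\lambda_\varepsilon-\log\lambda\\ \kappa_\varepsilon-\kappa\end{pmatrix}=\varepsilon^\sigma\,\mathsf M\begin{pmatrix}\cos(\omega\log\varepsilon)\\ \sin(\omega\log\varepsilon)\end{pmatrix}+o(\varepsilon^\sigma)\;.
\end{equation}
\end{proposition}

\begin{proof}
Let $U=V_0+v$ and $h_\varepsilon=V_\varepsilon-V_0$. Let $\chi$ be a smooth radial function which equals $0$ in $B_{R/2}$ and $1$ outside $B_R$. We look for a solution of $\Delta U_\varepsilon+e^{U_\varepsilon}=0$ of the form
\[
U_\varepsilon=V_\varepsilon+v+\zeta\;,\quad\zeta=\xi-\chi\,h_\varepsilon\;,
\]
where $\xi$, and therefore $U_\varepsilon$, is constant on $\partial\Omega$. Since $\Delta v=-e^{V_0}(e^v-1)$, the equation is
\[
L_\varepsilon\xi=L_\varepsilon(\chi\,h_\varepsilon)-(e^{V_\varepsilon}-e^{V_0})(e^v-1)-e^{V_\varepsilon+v}(e^\zeta-1-\zeta)\;.
\]
We use the $\varepsilon$-weight $\varrho=r^\delta\varepsilon^\sigma(r+\varepsilon)^{-\sigma}$, which is at most $\varepsilon^\delta$. By \eqref{Focus}, $r^2|e^{V_\varepsilon}-e^{V_0}|\le C\,\varepsilon^\sigma(r+\varepsilon)^{-\sigma}$, and $\chi\,h_\varepsilon$ is $O(\varepsilon^\sigma)$ in $C^2$. After multiplication by $|x|^2$, the first two terms on the right hand side are thus bounded in $\|\cdot\|_\varrho$, uniformly in $\varepsilon$. On any fixed ball for this norm, the third term and its Lipschitz constant are $O(\varepsilon^\delta)$.

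Lemma~\ref{Lem:Inverse} and the contraction principle give a unique solution in a closed ball $\|\xi\|_\varrho\le C$. By uniqueness and elliptic compactness, it depends continuously on $\varepsilon$ in $C(\overline\Omega)$. As $U_\varepsilon$ is bounded, it solves the equation in the whole of $\Omega$, and $U_\varepsilon(0)=-2\log\varepsilon$. We define $\log\lambda_\varepsilon$ as its boundary value and set $u_\varepsilon=U_\varepsilon-\log\lambda_\varepsilon$.

Let $\varepsilon\to0$ along a sequence such that $\varepsilon^{-i\omega}\to\alpha\in\mathbb C$. Up to a subsequence, $\varepsilon^{-\sigma}(U_\varepsilon-U)=\varepsilon^{-\sigma}(h_\varepsilon+\zeta)$ converges away from the origin to a solution of $L_0W_\alpha=0$. This limit equals a constant $\mathsf l(\alpha)$ on $\partial\Omega$, and
\begin{equation}\label{Jacobi}
W_\alpha={\rm Re}\big(A\,\alpha\,r^{-\sigma+i\omega}\big)+O(r^{\delta-\sigma})\;.
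\end{equation}
By Lemma~\ref{Lem:Inverse}~(i), these properties determine $W_\alpha$, which is therefore $\R$-linear in~$\alpha$. For a small fixed $r$, we have $\kappa_\varepsilon=\int_{\Omega\setminus B_r}e^{U_\varepsilon}-\int_{\partial B_r}\partial_rU_\varepsilon$, and similarly for $\kappa$. Hence $\varepsilon^{-\sigma}(\log\lambda_\varepsilon-\log\lambda)\to\mathsf l(\alpha)$ and
\[
\varepsilon^{-\sigma}(\kappa_\varepsilon-\kappa)\to\mathsf k(\alpha):=\int_{\Omega\setminus B_r}e^UW_\alpha-\int_{\partial B_r}\partial_rW_\alpha\;.
\]
This proves \eqref{Spiral}. To see that $\mathsf M$ is invertible, multiply the equation of $W_1$ by $W_i-\mathsf l(i)$ and that of $W_i$ by $W_1-\mathsf l(1)$, integrate over $\Omega\setminus B_r$ and subtract. We get
\[
\mathsf l(1)\,\mathsf k(i)-\mathsf l(i)\,\mathsf k(1)=\int_{\partial B_r}\big(W_i\,\partial_rW_1-W_1\,\partial_rW_i\big)\,.
\]
By interior estimates, \eqref{Jacobi} can be differentiated. As $r\to0$, the right hand side tends to $\omega\,|A|^2\,|\mathbb S^{d-1}|\ne0$.
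\end{proof}

\subsection{The local and non-local bifurcation problems}

It remains to find non-degenerate singular solutions. With the gauge $\|x\|_\Omega:=\inf\{s>0:x\in s\,\Omega\}$, define
\[
\Omega_t:=\big\{x\in\R^d:(1-t)\,|x|+t\,\|x\|_\Omega<1\big\}\;,\quad0\le t\le1\;.
\]
These domains are convex and $G$-invariant, with $\Omega_0=B_1$ and $\Omega_1=\Omega$.

\begin{theorem}\label{Thm:Main}
Assume that $\Omega$ is a centred bounded convex domain in $\R^d$, $3\le d\le9$, with $C^{2,\gamma}$ boundary, $\gamma\in(0,1)$. For all but finitely many $t\in[0,1]$, there is a non-degenerate singular solution in $\Omega_t$. If $\lambda_\infty$ is its parameter and $\kappa_\infty$ its mass, then \eqref{Eqn:Loc} with $\lambda=\lambda_\infty$ and \eqref{Eqn:NonLoc} with $\kappa=\kappa_\infty$ both have infinitely many solutions in $L^\infty\cap H^1_0(\Omega_t)$. The numbers of solutions tend to infinity as $\lambda\to\lambda_\infty$ and as $\kappa\to\kappa_\infty$.

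For any closed group $G\subset O(d)$ which fixes only the origin, these conclusions hold on an open and dense subset of the $G$-invariant bounded convex domains of class $C^{2,\gamma}$.
\end{theorem}

\begin{proof}
By \eqref{Spiral}, the continuous functions $\lambda_\varepsilon-\lambda_\infty$ and $\kappa_\varepsilon-\kappa_\infty$ change sign infinitely often, and different values of $\varepsilon$ give different solutions. So we only have to prove the existence of a non-degenerate singular solution. Fix $R$ such that $B_{2R}\subset\Omega_t$ for all~$t$. The torsion function of $\Omega_t$ depends continuously on $t$ in $C^2(\overline B_R)$. The constants in \eqref{SingBound}, and also $\delta$, can therefore be chosen independent of $t$.

\emph{An analytic equation.} In polar coordinates $(r,e)$, $\partial\Omega_t$ is the graph of $\rho_t(e)=(1-t+t\,\|e\|_\Omega)^{-1}$. Take smooth functions $j$ and $k$ on $[0,1]$ with $j'>0$, $k'\ge0$, $j(1)=R$ and $k(1)=1$, such that $j(r)=r$ and $k(r)=0$ near $0$. Then
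\[
r\,e\mapsto\big(j(r)+k(r)\,(\rho_t(e)-R)\big)\,e
\]
is a diffeomorphism from $\overline B_1$ to $\overline\Omega_t$. It commutes with $G$, is the identity near $0$, and is analytic in $t$, near $[0,1]$, with values in $C^{2,\gamma}$. We use it to identify functions on the two domains.

Let $X$ be the space of $G$-invariant functions on $\overline B_1\setminus\{0\}$ with finite norm
\[
\sup_{0<r\le1}r^{-\delta}\,\|v(r\,\cdot)\|_{C^{2,\gamma}(\{1/2\le|x|\le1\})}\;.
\]
Define $X'$ in the same way with $r^{2-\delta}$ and $C^{0,\gamma}$, and let $X''$ be the space of $G$-invariant functions in $C^{2,\gamma}(\mathbb S^{d-1})$. Singular solutions in $\Omega_t$ with $\lambda=e^\mu$ are the zeros of the real analytic map
\[
\mathcal F(t,v,\mu):=\Big(\Delta v+e^{V_0}(e^v-1)\,,\;(v+V_0)\big|_{\partial\Omega_t}-\mu\Big)\in X'\times X''\,,\quad v\in X\;.
\]
By Lemma~\ref{Lem:Apriori} and Schauder estimates, $D_{(v,\mu)}\mathcal F$ has closed range and finite dimensional kernel at every point of $[0,1]\times X\times\R$. Its index is therefore constant.

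In the ball, the solution $v=0$, $\lambda=2\,(d-2)$ is non-degenerate. Indeed, the mean of an element of the kernel is a combination of $r^{-\sigma\pm i\omega}$ which is $O(r^\delta)$, so it vanishes. The rest vanishes by \eqref{NonRadial} with $B=0$ and the maximum principle. By Lemma~\ref{Lem:Inverse}~(ii), the derivative is invertible at this point. So the index is zero, and non-degeneracy is equivalent to the invertibility of $D_{(v,\mu)}\mathcal F$.

\emph{Compactness.} Let $\mathcal Z$ be the set of non-degenerate zeros with $0<t<1$. It is locally a graph over $t$. By Proposition~\ref{Prop:Spiral}, each of its points is a limit of bounded solutions, and so satisfies \eqref{SingBound}. Since $\delta<\theta$, Schauder estimates show that $\overline{\mathcal Z}$ is compact in $[0,1]\times X\times\R$.

A point of $\overline{\mathcal Z}$ with $t=0$ is a positive solution in the punctured ball which tends to $+\infty$ at the centre. It is radial by the moving plane argument of \cite{GNN}, which applies because the caps do not contain the origin and the reflected singularity has the favourable sign. It then solves \eqref{ODE} with zero right hand side and with $H(-\infty)=0$, so that $v=0$. By the implicit function theorem, $\mathcal Z$ has exactly one point over each small $t>0$.

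\emph{Parity.} Near a point of $\overline{\mathcal Z}$ over $t_*$, the Lyapunov--Schmidt reduction identifies the zeros of $\mathcal F$ with a finite dimensional real analytic set. The degenerate zeros are given by one more analytic equation. Thus $\mathcal Z$ is locally a semi-analytic set of dimension one. Near the point, it consists of finitely many half-branches, each given by a convergent Puiseux series in $|t-t_*|$; see \cite{BT} for this description. By compactness, $\overline{\mathcal Z}$ is a finite graph. Its vertices are the points of $\overline{\mathcal Z}\setminus\mathcal Z$, and $t$ is strictly monotone on each edge.

At a vertex with $0<t_*<1$, parametrize a half-branch analytically by $s>0$, with $t-t_*=\pm s^m$ and $m$ minimal. For small $s<0$, the same series gives zeros of~$\mathcal F$, which are non-degenerate by analyticity. They form another half-branch, distinct from the first because $m$ is minimal. Half-branches are paired in this way, so an even number of them meet at the vertex. Hence, outside the finitely many values of $t$ which carry a vertex, the number of points of $\mathcal Z$ over $t$ has constant parity. It is odd, and in particular it is not zero.

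Density follows from $\Omega_t\to\Omega$ in $C^{2,\gamma}$ as $t\to1$. Openness follows from the implicit function theorem, with the function $\rho\in X''$ as the parameter in place of $t$.
\end{proof}

\section{Concluding remarks}

Convexity and the existence of a centre have replaced the moving planes in the analysis of blow-up. No bound on the energy or on the Morse index of the solutions was assumed, and no classification of entire or homogeneous solutions was needed. Non-radial profiles and singular lines are excluded directly by Theorem~\ref{Thm:Univ}.

Three questions are left open. We do not know whether exceptional values of $t$ really occur in Theorem~\ref{Thm:Main}. In a given centred domain a singular solution always exists, but our proof of infinite multiplicity needs a non-degenerate one. The proof of the universal estimates does not apply to convex domains without a centre, where the log-concave components of a solution may have their maxima at different points. Finally, Assumption~\eqref{Hyp} excludes non-integer powers and the Fermi--Dirac nonlinearity considered in \cite{DS}.

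\end{document}
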